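\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
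\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Qu}[Thm]{Question}
\newtheorem{Remk}[Thm]{Remark}
\newtheorem{Nota}[Thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity of normal surfaces]{Partial elimination, Frobenius and the sharp regularity bound for normal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^r$ be a non-degenerate normal surface of degree $d$ over an algebraically closed field. The Eisenbud--Goto conjecture predicts that $\reg(X)\le d-r+3$. Lazarsfeld's proof for smooth complex surfaces uses Kodaira vanishing and the fact that a general projection has short fibers. Both fail in characteristic $p>0$.

We prove the sharp inequality, with no restriction on the characteristic or on the type of the singularities, for every normal surface with $H^1(\cO_X)=0$ and for every normal surface which is not linearly normal. More precisely, a normal counterexample would have to be linearly normal, to satisfy $h^1(\cO_X)\ge\binom{r-1}{2}-h^0(\cI_X(2))$, to live in a characteristic dividing $d-r+3$, and to have regularity exactly $d-r+4$. This last case is left open.
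\end{abstract}

\maketitle
\noindent 2020 Mathematics Subject Classification: 14N05, 13D02, 14G17.\\
Keywords: Castelnuovo--Mumford regularity, normal surface, partial elimination ideal, Fitting ideal, Frobenius.

\tableofcontents

\section{Introduction}

Let $X\subset\PP^r$ be a non-degenerate projective variety of degree $d$ and codimension $e\ge1$ over an algebraically closed field $k$. Its regularity $\reg(X)$ is the least $m$ such that $H^i(\cI_X(m-i))=0$ for all $i>0$. Eisenbud and Goto \cite{EG} conjectured that $\reg(X)\le d-e+1$. For curves this is a theorem of Gruson, Lazarsfeld and Peskine \cite{GLP}, valid in every characteristic. The general conjecture was disproved by McCullough and Peeva \cite{MP}, and Han and Kwak \cite{HK} found counterexamples among singular surfaces in $\PP^4$.

For a surface the inequality reads
\begin{equation}\label{eq:EG}
\reg(X)\le d-r+3.
\end{equation}
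Completing work of Pinkham \cite{P}, Lazarsfeld \cite{L} proved it for smooth complex surfaces. Niu \cite{N} extended it to complex normal surfaces with rational, Gorenstein elliptic or log canonical singularities. These proofs project $X$ to $\PP^3$ and need two facts: the fibers of a general projection are $2$-normal, and $H^1(\cO_X(-1))=0$. In positive characteristic the first fact fails even for smooth surfaces (Example \ref{ex}), and so does Kodaira vanishing \cite{Mu, Ra1}. To our knowledge, (\ref{eq:EG}) has been known there only for special classes of surfaces (cf.\ \cite{EG, BLPS}).

We prove that a normal surface in characteristic $p>0$ satisfies (\ref{eq:EG}) in each of the following cases (Theorem \ref{main}):
\begin{itemize}
\item[(a)] $X$ is not linearly normal;
\item[(b)] $H^1(\cO_X)=0$, or $h^1(\cO_X)<\binom{r-1}{2}-h^0(\cI_X(2))$;
\item[(c)] $p$ does not divide $d-r+3$.
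\end{itemize}
Cases (a) and (b) hold for every $p$. They settle the conjecture for all incomplete embeddings of normal surfaces and for all embeddings of regular normal surfaces. We fall short of the full conjecture for normal surfaces in one respect: for a linearly normal surface of large irregularity with $p\mid d-r+3$, we obtain only $\reg(X)\le d-r+4$.

The method is to regard $\cO_X$ as a module over $\cO_{\PP^3}$ and to filter it by the degree in the eliminated variables. The annihilators of the graded pieces generalize Green's partial elimination ideals \cite{G}; see \cite{AK} for the use of this module structure and of these ideals in the study of projections. We do not bound the fibers of the projection. We bound the regularity of these annihilators, by comparing them with Fitting ideals.

In Section 2 we make this comparison. A length inequality over discrete valuation rings, combined with Frobenius powers, controls all graded pieces of degree at least four (Theorem \ref{thm:high}). The cubic piece is annihilated by a Fitting ideal which may be formed with one \emph{arbitrary} additional generator (Lemma \ref{lem:cubic}).

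In Section 3 we remove Kodaira vanishing from Lazarsfeld's construction (Theorem \ref{thm:lift}). Only the Frobenius-stable adjoint forms are lifted from a hyperplane section, and we show that their exterior products are enough.

In Section 4 we treat the cubic piece and prove the main theorem. We close with examples and with the remaining question.

\section{Partial elimination ideals and Fitting ideals}

Hypersurfaces satisfy (\ref{eq:EG}), so we assume $r\ge 4$.

\begin{Nota}
The following conventions are in force throughout.
\begin{itemize}
\item $k$ has characteristic $p>0$, $F$ is the absolute Frobenius, and $q$ is a power of $p$. The ideal generated by the $q$-th powers of the elements of $\fa$ is $\fa^{[q]}$.
\item $X\subset\PP^r$ is a non-degenerate normal surface of degree $d$. We put $e=r-2$ and $c=d-r+1\ge0$, so that (\ref{eq:EG}) reads $\reg(X)\le c+2$.
\item $x_3$ is a general linear form, and $C=X\cap\{x_3=0\}$. This is a smooth irreducible curve of genus $g$ which spans $\PP^{r-1}$ and lies in the smooth locus of $X$.
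\item $x_0,x_1,x_2,y_1,\dots,y_{e-1}$ are general linear forms, chosen after $C$. We put $U=\langle y_1,\dots,y_{e-1}\rangle$ and $S=k[x_0,\dots,x_3]$.
\item $\pi:X\to\PP^3$ is the finite morphism given by $x_0,\dots,x_3$, $\cO=\cO_{\PP^3}$, and $H=\{x_3=0\}\subset\PP^3$. By \cite[IV.3]{H}, $\pi$ maps $C$ birationally onto a nodal curve $\overline C\subset H$ of degree $d$.
\item $\cE=\pi_*\cO_X$ and $\cB_j=\bigoplus_{i=0}^j\Sym^iU\otimes\cO(-i)$. The image and the kernel of the natural map $\cB_j\to\cE$ are $\cE_j$ and $\cN_j$.
\end{itemize}
\end{Nota}

The fibers of $\pi$ over $H$ have length at most two, so $\cE_1=\cE$ along $H$. Hence $\cE/\cE_1$ is supported on a finite set $\Sigma$ disjoint from $H$. For $j\ge2$ put
\[
\fa_j=\ann(\cE_j/\cE_{j-1}),\qquad \fk_j=\Fitt_0(\cE/\cE_{j-1})\subset\fa_j,\qquad \fk=\fk_2 .
\]
If $e=2$, then $\fa_j$ is the sheaf associated with the $j$-th partial elimination ideal of \cite{G}.

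For an ideal $\fa$ of finite colength, $H^1(\fa(t))=0$ means that $S_t\to H^0(\cO/\fa(t))$ is onto. This property is preserved when $\fa$ or $t$ increases.

\begin{Lem}\label{lem:reduction}
Let $m\ge c+1$.
\begin{itemize}
\item[(a)] If $H^1(\cI_X(m))=0$, then $\reg(X)\le m+1$.
\item[(b)] If $H^1(\cN_2(m))=0$ and $H^1(\fa_j(m-j))=0$ for all $j\ge3$, then $H^1(\cI_X(m))=0$.
\end{itemize}
\end{Lem}
\begin{proof}
(a) The curve $C$ is $(c+2)$-regular by \cite{GLP}. The restriction sequence and Serre vanishing give $H^2(\cI_X(t))=0$ for $t\ge c$ and $H^3(\cI_X(t))=0$ for $t\ge c-1$.

(b) By hypothesis the maps $H^0(\cB_2(m))\to H^0(\cE_2(m))$ and
\[
\Sym^jU\otimes S_{m-j}\to\Sym^jU\otimes H^0(\cO/\fa_j(m-j))\to H^0(\cE_j/\cE_{j-1}(m))\qquad(j\ge3)
\]
are onto. By induction on $j$, every section of $\cE_j(m)$ comes from a form of degree $m$. Finally $\cE_j=\cE$ for $j\gg0$.
\end{proof}

At a point of $\Sigma$ we write $(T,\fm)$ for the local ring of $\PP^3$, and $E$, $E_j$ for the stalks. Setting $x_3=1$, the $T$-algebra $E$ is generated by the $y_i$, and $E_j$ is spanned by their monomials of degree at most $j$.

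\begin{Lem}\label{lem:cubic}
We have $\Fitt_1(\cE/\cE_1)\subset\fa_3$. In particular, if $\cC$ is the quotient of $\cE/\cE_1$ by the image of any line bundle, then $\Fitt_0(\cC)\subset\fa_3$.
\end{Lem}
\begin{proof}
Write $M=E/E_1$ as a quotient of $T^n$. The ideal $\Fitt_1(M)$ is generated by the elements $u=\det(f,w_2,\dots,w_n)$, where $f\in T^n$ and the $w_i$ are relations. Let $b$ be a quadratic monomial in the $y_i$, lifted to $T^n$, and put $u'=\det(b,w_2,\dots,w_n)$. Cramer's rule gives $ub=u'f$ in $M$. Also $u'\in\Fitt_0(M/Tb)$, so $u'E\subset E_1+Tb\subset E_2$. Hence
\[
u\,y_ib\in u'E+y_iE_1\subset E_2 .
\]
Thus $uE_3\subset E_2$. The last statement follows from $\Fitt_0(M/Tf)\subset\Fitt_1(M)$.
\end{proof}

The pieces of higher degree require two more lemmas. The \emph{exponent} of a finite length module over a discrete valuation ring with uniformizer $\varpi$ is the least $N$ such that $\varpi^N$ annihilates it. Length is denoted by $\ell$.

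\begin{Lem}\label{lem:dvr}
Let $A$ be a finite algebra over a discrete valuation ring $O$, generated by elements $y_i$. Let $A_l$ be the span of their monomials of degree at most $l$. If $l\ge1$ and $A/A_{l-1}$ has finite length, then $\ell(A_l/A_{l-1})$ is at least the exponent of $A/A_l$.
\end{Lem}
\begin{proof}
Let $N$ be this exponent. Consider the $A$-module $D=\Hom_O(A,\operatorname{Frac}(O)/O)$, and let $D_l\subset D$ consist of the functionals vanishing on $A_l$. For $a\ge1$ put
\[
V_l^a=\{\varphi\in\varpi^{a-1}D_l:\ \varpi\varphi=0\}.
\]
Then $\ell(A/A_l)=\ell(D_l)=\sum_a\dim V_l^a$, and similarly for $l-1$. We have $V_l^a\subset V_{l-1}^a$ and $y_iV_l^a\subset V_{l-1}^a$. If $V_l^a=V_{l-1}^a$, this space is an $A$-submodule of $D$ whose elements vanish at $1$, so it is zero. But $V_l^a\ne0$ for $a\le N$. Therefore $\dim V^a_{l-1}>\dim V^a_l$ for $1\le a\le N$.
\end{proof}

The next argument is modelled on proofs of the Brian\c con--Skoda theorem by complexes on a blow-up (cf.\ \cite{LT, MMRS}).

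\begin{Lem}\label{lem:blowup}
Let $M\neq0$ be a $T$-module of finite length, with a minimal presentation matrix $\Psi$ having $n$ rows, and let $\ff=\Fitt_0(M)$. Let $W\to\Spec T$ be the normalized blow-up of the product of the ideals of minors $I_1(\Psi),\dots,I_n(\Psi)$. Define the invertible ideal $\fg$ on $W$ by $\ff\cO_W=\fg\cdot I_{n-1}(\Psi)\cO_W$. Then there is an $n_0$ such that, for all $q$,
\[
\fm^{n_0}\cdot\bigl(T\cap(\ff\fg^2)^q\bigr)\subset\ff^{[q]}.
\]
\end{Lem}
\begin{proof}
Let $P$ be the Eagon--Northcott complex of the matrix $\Psi^{[q]}$, so that $P_0=T$ and $H_0(P)=T/\ff^{[q]}$. Let $P_W$ be its pull-back to $W$, with homology sheaves $\cH_l$.

Locally on $W$, the matrix $\Psi$ is equivalent to $(\operatorname{diag}(g_1,\dots,g_n)\mid0)$, where $g_1\mid\dots\mid g_n$ and $g_n$ generates $\fg$. For such a matrix the Eagon--Northcott complex splits according to its multigrading. Thus $P_W$ is locally the direct sum of the map $(g_1\cdots g_n)^q:\cO_W\to\cO_W$ and of Koszul complexes on non-empty subsets of $\{g_1^q,\dots,g_n^q\}$, shifted into positive degrees. Hence $\cH_0=\cO_W/\ff^q\cO_W$, and $\fg^q\cH_l=0$ for $l\ge1$.

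We work in the derived category of $W$, with homological truncations $\tau_{\ge l}$. The inclusion $\ff^q\cO_W\to P_W$ lifts to $\tau_{\ge1}P_W$. Suppose that $\mathcal L\to\tau_{\ge l}P_W$ is a morphism from an invertible sheaf, with $l\ge1$. The composite $\fg^q\otimes\mathcal L\to\mathcal L\to\cH_l[l]$ factors through the zero map $\fg^q\otimes\cH_l[l]\to\cH_l[l]$. So the restriction to $\fg^q\mathcal L$ lifts to $\tau_{\ge l+1}P_W$. Applying this twice, we see that $(\ff\fg^2)^q\to P_W$ lifts to $\tau_{\ge3}P_W$.

The fibers of $W\to\Spec T$ have dimension at most two, so $\mathbb H^0(W,\tau_{\ge3}P_W)=0$. Hence every element of $T\cap(\ff\fg^2)^q$ lies in the kernel of
\[
T/\ff^{[q]}=H^0(P)\longrightarrow H^0\bigl(P\otimes_TR\Gamma(W,\cO_W)\bigr).
\]
This kernel is a quotient of $H^{-1}(P\otimes\Gamma)$, where $\Gamma$ is the cone of $T\to R\Gamma(W,\cO_W)$. The complex $\Gamma$ is bounded, has cohomology of finite length, and does not depend on $q$. So the kernel is annihilated by a fixed power of $\fm$.
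\end{proof}

\begin{Thm}\label{thm:high}{\bf(The pieces of degree at least four)}\newline
Suppose that $\fk$ is $c$-regular. Then $H^1(\fa_j(t))=0$ for all $j\ge4$ and $t\ge c+1-j$.
\end{Thm}
\begin{proof}
It is enough to prove this for $\fk_j$, and we may assume $\fk_j\ne\cO$. Fix a point where $M=E/E_{j-1}\ne0$, and use the notation of Lemma \ref{lem:blowup}.

The filtration induced on $E/\fm E$ increases strictly until it is exhausted. So $E/E_1$ needs at least $n+j-2$ generators, and $\fk\subset\fm^{n+j-2}$ at this point. Since $H^0(\fk(c))\ne0$, we get
\[
n+j-2\le c .
\]

Let $v$ be the valuation of a prime divisor of $W$ lying over the closed point. The module $M\otimes O_v$ has length $a=v(\ff)$ and exponent $N=v(\fg)>0$, and $a\le nN$. Apply Lemma \ref{lem:dvr} to $E\otimes O_v$ for $l=2,\dots,j-1$. This gives $v(\fk)\ge a+(j-2)N$, and therefore
\[
\frac{v(\ff\fg^2)}{v(\fk)}\le\frac{a+2N}{a+(j-2)N}\le1-\frac{j-4}{n+j-2}\le\lambda:=1-\frac{j-4}{c}.
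\]
As $W$ is normal, $\fk^{\lceil\lambda q\rceil}\cO_W\subset(\ff\fg^2)^q$. By Lemma \ref{lem:blowup}, applied at finitely many points, there is an $n_0$ with
\[
\fk^{\lceil\lambda q\rceil+n_0}\subset\fk_j^{[q]}\quad\text{for all }q .
\]

The $\nu$-th power of a $c$-regular ideal sheaf of finite colength is $\nu c$-regular \cite{Ch}. Hence $H^1(\fk_j^{[q]}(t'))=0$ for $t'\ge q(c-j+4)+c(n_0+1)$. If $t\ge c+1-j$ and $q=p^m$ is large, this applies to $t'=q(t+4)-4$.

Now $\fk_j^{[q]}=F^{m*}\fk_j$. Since $\PP^3$ is Frobenius split, $\cO(t)=\omega_{\PP^3}(t+4)$ is a direct summand of $F^m_*\cO(t')$. By the projection formula, $H^1(\fk_j(t))$ is a summand of $H^1(\fk_j^{[q]}(t'))=0$.
\end{proof}

\section{Lifting from a hyperplane section without Kodaira vanishing}

We use Lazarsfeld's kernel sheaves \cite{L}, but we allow a cokernel of finite length, and generators which are not polynomials.

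\begin{Def}
A map $\cB=\cB_1\oplus\cO(-1)^a\oplus\cO(-2)^b\to\cE$ is \emph{admissible} if it extends the natural map on $\cB_1$ and if $H^0(\cB(1))\to H^0(\cO_X(1))$ is injective. We denote its kernel by $\cN$, its cokernel by $\cC$, and put
\[
\cG=\cN^\vee(-2),\qquad \rho=\operatorname{rank}\cG=e+a+b .
\]
\end{Def}

The maps from $\cB_1$ and $\cB_2$ are admissible, with $a=0$. Since $X$ is Cohen--Macaulay, $\cE$ has local projective dimension one. So $\cN$ and $\cG$ are reflexive, and locally free outside $\Sigma$. A direct computation gives $c_1(\cG)=c-a$.

As $\cC$ has finite length, dualizing gives the exact sequence
\begin{equation}\label{eq:G}
0\to\cB^\vee(-2)\to\cG\to\pi_*\omega_X(2)\to0,
\end{equation}
whose restriction to $H$ is
\begin{equation}\label{eq:GH}
0\to\cB_H^\vee(-2)\to\cG_H\to\pi_*\omega_C(1)\to0 .
\end{equation}
The connecting maps in top cohomology are Serre dual to the maps on global sections induced by $\cB\to\cE$ and $\cB_H\to\pi_*\cO_C$.

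Locally, let $\Phi$ be a square presentation matrix of $\cE$, and let $\beta$ be a matrix lifting $\cB\to\cE$. Then $\cC$ is the cokernel of $(\Phi\mid\beta)$, and $\cG$ is the cokernel of its transpose. Hence
\begin{equation}\label{eq:fitt}
\operatorname{im}\bigl(\wedge^\rho\cG\to\det\cG\bigr)=\Fitt_0(\cC)(c-a).
\end{equation}

\begin{Lem}\label{lem:wedge}
Let $\cM$ be a $0$-regular coherent sheaf on $\PP^n$, where $n=2$ or $3$, and let $i\ge1$. Then $H^1((\wedge^i\cM)(-1))=0$. If $n=2$, then $\wedge^i\cM$ is $0$-regular and $\wedge^iH^0(\cM)\to H^0(\wedge^i\cM)$ is onto.
\end{Lem}
\begin{proof}
Take an exact sequence $L_2\to L_1\to L_0\to\cM\to0$, where $L_j$ is a sum of copies of $\cO_{\PP^n}(-j)$. Let $\mathcal J$ and $\mathcal Z$ be the image and the kernel of $L_1\otimes\wedge^{i-1}L_0\to\wedge^iL_0$. The cokernel is $\wedge^i\cM$. With $D^2$ denoting the divided square, the natural map
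\[
(L_2\otimes\wedge^{i-1}L_0)\oplus(D^2L_1\otimes\wedge^{i-2}L_0)\to\mathcal Z
\]
is onto at the generic point. Its source is a sum of copies of $\cO_{\PP^n}(-2)$, so $H^n(\mathcal Z(2-n))=0$. Thus
\[
H^1((\wedge^i\cM)(-1))\subset H^2(\mathcal J(-1))\subset H^3(\mathcal Z(-1))=0 .
\]
If $n=2$, then also $H^1(\mathcal J)\subset H^2(\mathcal Z)=0$, and $H^2((\wedge^i\cM)(-2))=0$ by global generation.
\end{proof}

Recall that a general hyperplane section of $C$ is in linearly general position. Indeed, a curve for which this fails is strange \cite[Lemma 1.1]{Rt}, and the only smooth strange curves are lines and conics \cite[IV.3.9]{H}. Surfaces on a quadric in $\PP^4$ have to be set aside; part (b) below is a classical argument of Roth.

\begin{Lem}\label{lem:quadric}
Let $r=4$.
\begin{itemize}
\item[(a)] If $X$ lies on a quadric, then $H^1(\cI_X(t))=0$ for all $t$.
\item[(b)] If $d\ge5$ and $C$ lies on a quadric surface, then $X$ lies on a quadric.
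\end{itemize}
\end{Lem}
\begin{proof}
(a) The quadric $Y$ has rank at least three, and $\cI_{X/Y}$ is a locally maximal Cohen--Macaulay divisorial sheaf on it. In ranks five and three, every divisorial sheaf is a twist of $\cO_Y$ or of the ideal of a plane. In rank four there are also the higher symbolic powers of the ideal of a plane, but these have depth two at the vertex. So $H^1(\cI_{X/Y}(t))=0$ for all $t$.

(b) By semicontinuity every hyperplane section of $X$ lies on a quadric surface. Let $\Pi$ be a general plane. The points $X\cap\Pi$ lie on at most one conic. For a hyperplane $H'\supset\Pi$, the curve $X\cap H'$ is Cohen--Macaulay and has no component in $\Pi$. It lies in no plane, because $H^1(\cI_X)=0$. So the restriction
\[
H^0(\cI_{X\cap H'/H'}(2))\to H^0(\cI_{X\cap\Pi/\Pi}(2))
\]
is injective, hence bijective. These spaces therefore form a trivial line bundle over the pencil of the $H'$. A trivializing section is a section of the pull-back of $\cO_{\PP^4}(2)$ to the blow-up along $\Pi$, and it defines a quadric containing $X$.
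\end{proof}

For the rest of this section, \emph{if $r=4$ we assume that $X$ lies on no quadric}.

\begin{Prop}\label{prop:nohom}
Let $\cB\to\cE$ be admissible. Suppose that $i=\rho$, or that $\cB=\cB_2$ and $i=\rho-1$. Then for $m\ge1$ there is no non-zero map of sheaves on $C$
\[
\theta:F^{m*}\bigl(\pi^*(\wedge^{i-1}\cG_H)\otimes\cO_C(1)\bigr)\to\omega_C .
\]
\end{Prop}
\begin{proof}
The map $H^0(\cB_H)\to H^0(\cO_C)$ is bijective, and $H^0(\cB_H(1))\to H^0(\cO_C(1))$ is injective. By (\ref{eq:GH}), the bundle $\cG_H$ is $0$-regular, hence globally generated.

Let $\gamma$ be the largest integer with $H^0(\omega_C(-\gamma))\ne0$, and fix $0\ne w\in H^0(\omega_C(-\gamma))$. These depend only on $C$, so the remaining coordinates are general with respect to $w$. Suppose that $\theta\ne0$, and put $q=p^m$. Global generation gives $H^0(\omega_C(-q))\ne0$, so $\gamma\ge q\ge2$.

\smallskip\noindent\emph{Step 1. Sections annihilated by $\theta$.}
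For a quadratic form $u$ on $\PP^r$, lift $uw$ by (\ref{eq:GH}) to $\sigma_u\in H^0(\cG_H(1-\gamma))$. For any $t_2,\dots,t_{i-1}\in H^0(\cG_H)$, the value of $\theta$ on the pull-back of $\sigma_u\wedge t_2\wedge\dots\wedge t_{i-1}$ lies in $H^0(\omega_C(-q\gamma))=0$. Let $h$ be the dimension of the span of the $\sigma_u$ in the fiber of $\cG_H$ at the generic point of $\overline C$. Since $\theta\ne0$, we must have $\rho-h\ge i-1$.

The curve $\overline C$ has a node, because $C$ is not planar. By generality, $w$ does not vanish at the two points over any node, and quadrics separate these points. So two of the $\sigma_u$ are independent in the fiber at each node, and $h\ge2$. This is a contradiction if $i=\rho$.

From now on $\cB=\cB_2$, $i=\rho-1$ and $h=2$. Any product $\sigma_u\wedge\sigma_{u'}\wedge\sigma_{u''}$ vanishes on $\overline C$, so it gives a section of
\[
(\wedge^3\cG_H)(3-3\gamma-d)=(\wedge^{\rho-3}\cG_H)^\vee(c+3-3\gamma-d).
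\]
The twist is negative and $\cG_H$ is globally generated, so this section is zero. Hence \emph{the $\sigma_u$ generate a subsheaf of rank two on $H$}.

\smallskip\noindent\emph{Step 2. The case $e\ge3$.}
Outside $\overline C$, view $\sigma_u$ as a section of a twist of $\cB_H^\vee$. The component of (\ref{eq:GH}) along a generator $b\in\{1,y_1,y_2\}$ is the pull-back of the residue sequence of $\overline C\subset H$ under multiplication by $b$. So the $b$-component of $\sigma_u$ is a homogeneous rational function of negative degree, with a simple pole along $\overline C$ and with Poincar\'e residue $buw$, up to a fixed sign.

Let $P_1,\dots,P_d$ be the points of $C\cap\{x_2=0\}$, and set $x_0=1$. Expand in partial fractions on the line $x_2=0$, and evaluate at $x_1=0$. For $u=b'\in\{1,y_1,y_2\}$ we obtain the $3\times3$ matrix
\[
\Bigl(\sum_{\nu=1}^d\kappa_\nu\,\frac{b(P_\nu)\,b'(P_\nu)}{x_1(P_\nu)}\Bigr)_{b,b'},\qquad\kappa_\nu=\pm\frac{w}{dx_2}(P_\nu)\ne0 .
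\]
By the Cauchy--Binet formula its determinant is
\[
\sum_{|J|=3}\det\bigl(b(P_\nu)\bigr)_{b,\,\nu\in J}^2\ \prod_{\nu\in J}\frac{\kappa_\nu}{x_1(P_\nu)} .
\]
Consider this as a rational function of the linear form $x_1$. Multiply it by $x_1(P_1)x_1(P_2)x_1(P_3)$, and specialize $x_1$ to a form which vanishes at $P_1,P_2,P_3$ and at no other $P_\nu$. Such a form exists, since the points are in linearly general position in $\PP^e$ and $e\ge3$. Exactly one term survives, and it is non-zero. So the determinant is non-zero for general $x_1$, which contradicts Step 1.

\smallskip\noindent\emph{Step 3. The case $e=2$: a lower bound for the genus.}
Now $\rho=3$ and $c=d-3$. From $\gamma\ge2$ and Castelnuovo's bound \cite[IV.6.4]{H} we get
\begin{equation}\label{eq:cast}
d\le g-1\le d^2/4-d,\qquad\text{so that }d\ge8 .
\end{equation}
Saturating the subsheaf generated by the $\sigma_u$ gives an exact sequence
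\[
0\to\cH\to\cG_H\to\cI_\Delta(n-1)\to0,
\]
where $\cH$ is a bundle of rank two and $\Delta\subset H$ is finite. Since $\cG_H$ is globally generated and $\cH$ is generically generated by global sections, we have $0\le n-1\le c$ and $H^2(\cH(-1))=H^0(\cH^\vee(-2))^\vee=0$. Hence $H^1(\cI_\Delta(n-2))=0$, and $\ell(\Delta)\le\binom n2$.

By Step 1, $\Delta$ contains no node of $\overline C$. So the line bundle $L=\cI_\Delta\cO_C(n)$ has degree at least $nd-\binom n2$. The map $\theta$ annihilates the pull-back of $\cH$, and therefore factors through $F^{m*}L$. Thus $q\deg L\le2g-2$, and
\begin{equation}\label{eq:lower}
nd-\tbinom n2\le g-1 .
\end{equation}

\smallskip\noindent\emph{Step 4. The case $e=2$: an upper bound for the genus.}
The map $\cG_H\to\cO_H(n-1)$ is a section of $\cN_H(n+1)$. It is thus a form
\[
Q=Q_0+Q_1y_1+Q_2y_1^2,\qquad Q_l\in k[x_0,x_1,x_2],
\]
of degree $n+1<d$ which vanishes on $C$. By Lemma \ref{lem:quadric}(b), $n\ge2$. The $Q_l$ have finitely many common zeros in $H$: outside $\overline C$ these lie in $\Delta$, and no non-zero $Q_l$ vanishes on $\overline C$.

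Let $o$ be the center of the projection, and let $\Pi$ be a general plane through $o$ in the span of $C$. Then $\Pi$ is a general plane and $o$ is a general point of it. Let $s\le n+1$ be the least degree of a curve in $\Pi$ through $Z=C\cap\Pi$. Thus $d\ge s(s+1)/2$.

We claim that $Q|_\Pi$ has no common component with a general curve of degree $s$ through $Z$. Such a component would be a fixed component of that linear system. It would miss $o$, so its equation would be monic in $y_1$, of degree one or two.
\begin{itemize}
\item If the degree is two, the restrictions of the $Q_l$ to a general line have a common factor of degree $n-1\ge1$. This is impossible.
\item If the degree is one, the fixed line meets $Z$, by the minimality of $s$. The variety of pairs (plane, point of $C$ on it) is irreducible, so every point of $Z$ then lies on a fixed line. No three points of $Z$ are collinear, so $d\le2s$. This forces $s\le3$ and $d\le6$, contrary to (\ref{eq:cast}).
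\end{itemize}

So $Z$ lies in a complete intersection of type $(s,n+1)$. Put $\alpha=s+n-1$, and let $(h_l)$ be the $h$-vector of $Z$. Comparison with the complete intersection gives $h_l=0$ for $l>\alpha$ and $h_{\alpha-l}\le l+1$. Moreover $h_l=l+1$ for $l<s$, and $h_l$ is non-increasing for $l\ge s-1$. Hence $h_{\alpha-l}\le h_l$ for $l\le\alpha/2$, and so $\sum lh_l\le\alpha d/2$. Castelnuovo's estimate $g\le\sum_{l\ge1}(l-1)h_l$ now gives
\begin{equation}\label{eq:upper}
g-1\le(s+n-3)d/2 .
\end{equation}

\smallskip\noindent\emph{Step 5. The case $e=2$: conclusion.}
We have $n<d/3$. Otherwise, since $n\le d$, the left side of (\ref{eq:lower}) would be at least $5d^2/18$, contrary to (\ref{eq:cast}). Put $t=n+3-s\ge2$. By (\ref{eq:lower}) and (\ref{eq:upper}),
\[
t\,s(s+1)/2\le td\le n(n-1).
\]
In particular $t<n/3$, so $s>2n/3$. If $t\ge5$, the left side exceeds $\frac52\cdot\frac49n^2>n^2$. If $t=3$ or $4$, then $n\le s+1$, and the right side is at most $s(s+1)$. If $t=2$, the right side is $(s-1)(s-2)$. Each case is a contradiction.
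\end{proof}

The lifting of Frobenius-stable sections in the next proof is a standard substitute for Kodaira vanishing (cf.\ \cite{Sc}).

\begin{Thm}\label{thm:lift}{\bf(Lifting exterior products)}\newline
With $\cB$ and $i$ as in Proposition \ref{prop:nohom}, the map $\wedge^iH^0(\cG)\to H^0(\wedge^i\cG_H)$ is onto.
\end{Thm}
\begin{proof}
Choose $n\ge1$ with $H^1(\omega_X(p^n))=0$. Let $\cK$ be the kernel of the surjective trace map $F^n_*\omega_C\to\omega_C$. Let $\cG'$ be the pull-back of the extension (\ref{eq:GH}) along this map. We have exact sequences
\[
0\to\cB_H^\vee(-2)\to\cG'\to(\pi_*F^n_*\omega_C)(1)\to0,\qquad 0\to\pi_*\cK(1)\to\cG'\to\cG_H\to0 .
\]

The trace maps of $\omega_X(C)$ and of $\omega_C$ commute with the residue, and $H^0(\omega_X(C)(p^n))\to H^0(\omega_C(p^n))$ is onto. So the image of $H^0((F^n_*\omega_C)(1))$ in $H^0(\omega_C(1))$ lifts to $H^0(\omega_X(2))$. By (\ref{eq:G}) it lifts further to $H^0(\cG)$. The sections of $\cB_H^\vee(-2)$ lift as well. Hence the image of $H^0(\cG')$ in $H^0(\cG_H)$ is contained in the image of $H^0(\cG)$.

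The trace induces a bijection onto $H^1(\omega_C)$ and a surjection onto $H^1(\omega_C(-1))$. So $\cG'$ is $0$-regular, for the same reason as $\cG_H$. By Lemma \ref{lem:wedge}, it remains to prove that $H^0(\wedge^i\cG')\to H^0(\wedge^i\cG_H)$ is onto.

The kernel of $\wedge^i\cG'\to\wedge^i\cG_H$ is a quotient of $\pi_*\cK(1)\otimes\wedge^{i-1}\cG'$. Since $i\ge2$, there is an exact sequence
\[
(\pi_*\cK(1))^{\otimes2}\otimes\wedge^{i-2}\cG'\to\pi_*\cK(1)\otimes\wedge^{i-1}\cG'\to\pi_*\cK(1)\otimes\wedge^{i-1}\cG_H\to0 .
\]
These are sheaves on $\overline C$, where $H^1$ is right exact. The sheaf $\cG'$ is globally generated, and $(\pi_*\cK)^{\otimes2}\to\pi_*(\cK^{\otimes2})$ is onto with kernel of finite length. So it is enough to prove that
\begin{equation}\label{eq:two}
H^1(C,\cK\otimes\cK(2))=0,\qquad H^1\bigl(C,\cK(1)\otimes\pi^*\wedge^{i-1}\cG_H\bigr)=0 .
\end{equation}

Let $\cD=F_*\cO_C/\cO_C=\ker(F_*\omega_C\to\omega_C)$. Both $\cK$ and $\cK^\vee\otimes\omega_C=F^n_*\cO_C/\cO_C$ have filtrations with quotients $F^l_*\cD$, $0\le l<n$. By Raynaud's theorem \cite[4.1.1]{Ra2}, $\cD\otimes L$ has no cohomology for a general line bundle $L$ of degree zero. The map $L\mapsto L^{p^l}$ is surjective, so the same holds for $F^l_*\cD$. By Riemann--Roch, $\cK$ and $\cK^\vee\otimes\omega_C$ are therefore semistable of slope $g-1$. The first group in (\ref{eq:two}) is dual to $\Hom(\cK(2),\cK^\vee\otimes\omega_C)$, so it vanishes.

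If the second group were non-zero, Serre duality would give a non-zero map from $\pi^*(\wedge^{i-1}\cG_H)\otimes\cO_C(1)$ to some $F^l_*\cD\subset F^{l+1}_*\omega_C$. Its adjoint would contradict Proposition \ref{prop:nohom}.
\end{proof}

\begin{Coro}\label{cor:lift}
\begin{itemize}
\item[(a)] For every admissible map, $\Fitt_0(\cC)$ is $(c-a)$-regular. In particular $\fk$ is $c$-regular.
\item[(b)] $H^1(\cN_2(t))=0$ for $t\ge c+1$.
\end{itemize}
\end{Coro}
\begin{proof}
In (a) put $\cM=\Fitt_0(\cC)(c-a)$ and $i=\rho$. In (b) put $\cM=\cN_2(c+2)=\cG^\vee\otimes\det\cG$ and $i=\rho-1$. In both cases there is a map $\wedge^i\cG\to\cM$ which is an isomorphism along $H$. By Theorem \ref{thm:lift}, $H^0(\cM)\to H^0(\cM_H)$ is onto. As $\cM_H$ is $0$-regular by Lemma \ref{lem:wedge}, the same holds for all twists $t\ge0$. So $H^1(\cM(t-1))\to H^1(\cM(t))$ is injective for $t\ge0$, and Serre vanishing gives $H^1(\cM(t))=0$ for $t\ge-1$.

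The other vanishings in (a) hold because the ideal has finite colength and $c-a=c_1(\cG_H)\ge0$.
\end{proof}

\section{The cubic piece and the regularity of normal surfaces}

The \emph{quadratic deficiency} of $X$ (cf.\ \cite{Z}) is
\[
\varepsilon(X)=\tbinom{r-1}{2}-h^0(\cI_X(2))=\operatorname{rank}\cB_2-h^0(\cI_X(2)).
\]

\begin{Thm}\label{main}{\bf(The Eisenbud--Goto bound for normal surfaces)}\newline
Let $X\subset\PP^r$ be a non-degenerate normal surface of degree $d$ over an algebraically closed field of characteristic $p>0$. Then $\reg(X)\le d-r+3$ in each of the following cases:
\begin{itemize}
\item[(a)] $X$ is not linearly normal;
\item[(b)] $h^1(\cO_X)=0$, or $h^1(\cO_X)<\varepsilon(X)$;
\item[(c)] $p$ does not divide $d-r+3$.
\end{itemize}
In all cases $\reg(X)\le d-r+4$.
\end{Thm}
\begin{proof}
If $X$ lies on a quadric in $\PP^4$, use Lemmas \ref{lem:quadric}(a) and \ref{lem:reduction}(a). Otherwise Corollary \ref{cor:lift} and Theorem \ref{thm:high} apply. By Lemma \ref{lem:reduction}, for $m\ge c+1$,
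\[
H^1(\fa_3(m-3))=0\quad\Longrightarrow\quad\reg(X)\le m+1 .
\]
Since $\fk\subset\fa_3$ and $H^1(\fk(c-1))=0$, we may always take $m=c+2$. This gives the last assertion. For the sharp bound we have to prove that
\begin{equation}\label{eq:goal}
H^1(\fa_3(c-2))=0 .
\end{equation}

(a) Choose $f\in H^0(\cO_X(1))$ which is not the restriction of a linear form. It defines an admissible map $\cB_1\oplus\cO(-1)\to\cE$ with $a=1$. The ideal $\Fitt_0(\cC)$ is $(c-1)$-regular by Corollary \ref{cor:lift}, and it is contained in $\fa_3$ by Lemma \ref{lem:cubic}. This proves (\ref{eq:goal}).

(b) We may assume that $X$ is linearly normal and that $\fk_3\ne\cO$. Take $\cB=\cB_2$, so that $\Fitt_0(\cC)=\fk_3$, and put $\iota=h^1(\cO_X)$ and $\varepsilon=\varepsilon(X)$. By (\ref{eq:G}) and duality, $H^1(\cG(t))=H^1(\cO_X(-t-2))^\vee$. The groups $H^2(\cG(t))$ and $H^3(\cG(t))$ are dual to the cokernel and the kernel of $H^0(\cB_2(-t-2))\to H^0(\cO_X(-t-2))$. Therefore
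\[
H^2(\cG(-2))=H^2(\cG(-3))=H^3(\cG(-3))=0,\qquad h^3(\cG(-4))=h^0(\cI_X(2)).
\]

Form the universal extension
\[
0\to\cG\to\cM\to H^1(\cG(-2))\otimes\cO(2)\to0 .
\]
The four groups above do not change when $\cG$ is replaced by $\cM$, and $H^1(\cM(-2))=0$. Since $C$ is connected, $x_3:H^1(\cO_X(-1))\to H^1(\cO_X)$ is injective. Dually, $x_3:H^1(\cG(-2))\to H^1(\cG(-1))$ is onto, so $H^1(\cM(-1))=0$. Thus $\cM$ is $0$-regular.

As $\cM$ is globally generated, every non-zero map $\cM\to\cO$ splits. Also $\Hom(\cM,\cO)=H^3(\cM(-4))^\vee$. Hence
\[
\cM=\cM'\oplus\cO^{\,h^0(\cI_X(2))},\qquad H^3(\cM'(-4))=0 .
\]
It follows that $\cM'(-1)$ is $0$-regular. Its rank is $\varepsilon+\iota$, and its first Chern class is
\[
c'=(c+2\iota)-(\varepsilon+\iota)=c+\iota-\varepsilon .
\]
Locally $\cM'$ and $\cG$ agree up to free summands. So (\ref{eq:fitt}) gives a surjection $\wedge^{\varepsilon+\iota}(\cM'(-1))\to\fk_3(c')$ with kernel of finite length. By Lemma \ref{lem:wedge}, $H^1(\fk_3(c'-1))=0$.

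Since $\fk_3\ne\cO$, the rank $\varepsilon+\iota$ is positive. So $\iota<\varepsilon$ also in the case $\iota=0$. Thus $c'-1\le c-2$, and (\ref{eq:goal}) follows from $\fk_3\subset\fa_3$.

(c) Regard $\fk$ and $\fa_3$ as homogeneous ideals of $S[x_3^{-1}]$. A derivation maps $\Fitt_0$ of a module into $\Fitt_1$, so $\partial\fk/\partial x_l\subset\fa_3$ by Lemma \ref{lem:cubic}. Let $G\in S[x_3^{-1}]$ be homogeneous of degree $c-2$. Since $H^1(\fk(c-1))=0$, there are $G_l\in S_{c-1}$ with $G_l\equiv x_lG$ modulo $\fk$, for $0\le l\le3$. By Euler's formula,
\[
\sum_{l=0}^3\frac{\partial G_l}{\partial x_l}\equiv\sum_{l=0}^3\frac{\partial(x_lG)}{\partial x_l}=(c+2)\,G\pmod{\fa_3}.
\]
As $c+2=d-r+3$ is invertible in $k$, the class of $G$ is represented by a polynomial. This is (\ref{eq:goal}).
\end{proof}

\begin{Remk}
In (a) the section $f$ is not a polynomial, so it cannot be used as a generator in Lemma \ref{lem:reduction}. It serves only to produce elements of $\fa_3$. The proof of (b) extends an observation of Kwak \cite[Lemma 3.1]{K}: the dual of Lazarsfeld's bundle gains one degree of regularity when $X$ is linearly normal, has $H^1(\cO_X)=0$ and lies on no quadric.
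\end{Remk}

\begin{Coro}
Let $X\subset\PP^r$ be a non-degenerate normal surface over an algebraically closed field. Then (\ref{eq:EG}) holds if
\begin{itemize}
\item[(a)] $h^1(\cO_X)<\min\{d-r+1,\,r-2\}$, or
\item[(b)] $r=4$ and $h^1(\cO_X)\le2$, or
\item[(c)] the characteristic is zero.
\end{itemize}
\end{Coro}
\begin{proof}
For (c), spread $X$ out over a finitely generated $\mathbb Z$-algebra in which $d-r+3$ is invertible. Apply Theorem \ref{main}(c) to a general closed geometric fiber, and use semicontinuity.

In characteristic $p$, the $d$ points of a general section $X\cap\PP^e$ are in linearly general position. They impose at least $\min\{d,2e+1\}$ conditions on quadrics, so $\varepsilon(X)\ge\min\{c,e\}$. This gives (a). In (b), either $X$ lies on a quadric and Lemma \ref{lem:quadric}(a) applies, or $\varepsilon(X)=3$.
\end{proof}

\begin{Ex}\label{ex}
(a) Theorem \ref{main}(a) is sharp for all $d\ge r\ge5$ and every $p$, as the usual scrolls show (cf.\ \cite{L}). Put $n=d-1$, and let $D\subset\PP^{r-2}$ be the smooth rational curve
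\[
(s^n:s^{n-1}t:\dots:s^{n-r+4}t^{r-4}:st^{n-1}:t^n).
\]
The line on which the first $r-3$ coordinates vanish meets $D$ in a scheme of length $d-r+3$. Join the points of $D$ to the corresponding points of a line in $\PP^r$ disjoint from $\PP^{r-2}$. This gives a smooth scroll of degree $d$ which is not linearly normal, and its regularity is $d-r+3$.

(b) Embed $\PP^2$ in $\PP^8$ by the monomials $z_iz_j^q$. Every tangent line meets the surface in length at least $q$. The tangent planes sweep out the Segre fourfold, which meets the center of every projection to $\PP^3$. So $\pi$ has a fiber containing a collinear scheme of length $q$, and $\cE_{q-2}\ne\cE$. Thus graded pieces of arbitrarily high degree occur for smooth surfaces. For $p=2$ the number $d-r+3=q^2+2q-4$ is divisible by $p$, and the surface is covered by (a) and (b) of Theorem \ref{main}, but not by (c).
\end{Ex}

The proof of Theorem \ref{main} reduces what is left of (\ref{eq:EG}) for normal surfaces to one vanishing.

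\begin{Qu}
Let $X$ be a linearly normal, normal surface with $h^1(\cO_X)\ge\varepsilon(X)$, in a characteristic dividing $d-r+3$. Does $H^1(\fa_3(d-r-1))=0$ still hold?
\end{Qu}

\begin{thebibliography}{MMRS}

\bibitem[AK]{AK} J. Ahn and S. Kwak, \emph{Graded mapping cone theorem, multisecants and syzygies}, J. Algebra 331 (2011), 243--262.

\bibitem[BLPS]{BLPS} M. Brodmann, W. Lee, E. Park and P. Schenzel, \emph{On surfaces of maximal sectional regularity}, arXiv:1502.01770.

\bibitem[Ch]{Ch} K. Chandler, \emph{Regularity of the powers of an ideal}, Comm. Algebra 25 (1997), 3773--3776.

\bibitem[EG]{EG} D. Eisenbud and S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984), 89--133.

\bibitem[G]{G} M. Green, \emph{Generic initial ideals}, in: Six Lectures on Commutative Algebra, Progr. Math. 166, Birkh\"auser, 1998, 119--186.

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. 72 (1983), 491--506.

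\bibitem[H]{H} R. Hartshorne, \emph{Algebraic Geometry}, Graduate Texts in Math. 52, Springer, 1977.

\bibitem[HK]{HK} J. I. Han and S. Kwak, \emph{Surface counterexamples to the Eisenbud--Goto conjecture}, arXiv:2210.07174.

\bibitem[K]{K} S. Kwak, \emph{Generic projections, the equations defining projective varieties and Castelnuovo regularity}, Math. Z. 234 (2000), 413--434.

\bibitem[L]{L} R. Lazarsfeld, \emph{A sharp Castelnuovo bound for smooth surfaces}, Duke Math. J. 55 (1987), 423--429.

\bibitem[LT]{LT} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981), 97--116.

\bibitem[MMRS]{MMRS} L. Ma, P. McDonald, Rebecca R.G. and K. Schwede, \emph{The Brian\c con--Skoda theorem for pseudo-rational and Du Bois singularities}, preprint, 2025.

\bibitem[MP]{MP} J. McCullough and I. Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018), 473--496.

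\bibitem[Mu]{Mu} D. Mumford, \emph{Pathologies III}, Amer. J. Math. 89 (1967), 94--104.

\bibitem[N]{N} W. Niu, \emph{Castelnuovo--Mumford regularity bounds for singular surfaces}, Math. Z. 280 (2015), 609--620.

\bibitem[P]{P} H. Pinkham, \emph{A Castelnuovo bound for smooth surfaces}, Invent. Math. 83 (1986), 321--332.

\bibitem[Ra1]{Ra1} M. Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C. P. Ramanujam, A Tribute, Springer, 1978, 273--278.

\bibitem[Ra2]{Ra2} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982), 103--125.

\bibitem[Rt]{Rt} J. Rathmann, \emph{The uniform position principle for curves in characteristic $p$}, Math. Ann. 276 (1987), 565--579.

\bibitem[Sc]{Sc} K. Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014), 69--87.

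\bibitem[Z]{Z} F. L. Zak, \emph{Projective invariants of quadratic embeddings}, Math. Ann. 313 (1999), 507--545.

\end{thebibliography}

\end{document}
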